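# Uniform triangulations and quadrangulations: conformal structure and random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uniform random triangulations and quadrangulations, uniformized as Riemann surfaces, converge to $\sqrt{8/3}$-Liouville quantum gravity, jointly in measure and metric. We also prove that simple random walk on them converges, in the quenched sense and with a clock linear in the volume, to Liouville Brownian motion. Both results hold in the plane and on the sphere.

## 1. Introduction

Angel and Curien [AC] used the spatial Markov property to compute percolation thresholds and exponents on random maps. One of their motivations was the KPZ relation. That relation rests on the conjecture that conformally embedded random maps converge to Liouville quantum gravity (LQG) [DS, C]. The dynamical form of the conjecture says that simple random walk converges to Liouville Brownian motion [Be, GRV]. We prove both for uniform triangulations and quadrangulations.

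### Results

Let $M$ be the uniform infinite planar triangulation (loops and multiple edges allowed) or quadrangulation, with root vertex $o$ and graph distance $d$. Gluing regular unit polygons makes $M$ a Riemann surface. We extend $d$ to all its points by rounding to a nearby vertex.

Write $\mathrm{Ball}(x,r)$ for graph balls and $B(z,r)$ for Euclidean disks. Write $|S|$ for the number of corners of a set $S$ of vertices or of faces. Put
$$d_n=2^{-n}d,\qquad \mu_n(\{x\})=16^{-n}\deg x .$$

Let $(D,\mu)$ be the metric and area measure of the $\sqrt{8/3}$-quantum cone, multiplied by the constants that make it the metric-measure limit of $(M,d_n,\mu_n)$. Embed it in $\mathbb C$ with marked points $0,\infty$, with $\mu(B(0,1))=1$, and with a uniform rotation.

Call maps $\pi_n:M\to\mathbb C$ an *approximation* of $(D,\mu)$ if $\pi_n(o)\to0$, if $(\pi_n)_*\mu_n\to\mu$ vaguely, and if for every $R$
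$$d_n(x,y)-D(\pi_nx,\pi_ny)\to0\quad\text{uniformly for }x,y\in \mathrm{Ball}(o,R2^n)\cup\pi_n^{-1}B(0,R).$$

**Theorem 1.** *Almost surely there is a conformal isomorphism $\varphi:M\to\mathbb C$ with $\varphi(o)=0$. Let $\varphi_n$ be $\varphi$ rotated uniformly and dilated so that $\inf\{r:\mu_n(|\varphi_n|\le r)\ge1\}=1$. Each $(M,\varphi_n)$ can be coupled with $(D,\mu)$ so that $\varphi_n$ is an approximation, in probability.*

Liouville Brownian motion with conductivity $\sigma$ is the diffusion with Dirichlet form $\sigma\int|\nabla f|^2dz$ on $L^2(\mu)$.

**Theorem 2.** *There is a deterministic $\sigma\in(0,\infty)$, depending only on the face degree, with the following property. Let $X$ be simple random walk from $o$. In the couplings of Theorem 1, the conditional law of $(\varphi_n(X_{\lfloor16^nt\rfloor}))_{t\ge0}$ given $(M,\varphi_n)$ converges in probability to the law of Liouville Brownian motion from $0$ with conductivity $\sigma$. The topology on paths is locally uniform convergence.*

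**Theorem 3.** *Let $M_N$ be a uniform rooted triangulation or quadrangulation of the sphere with $N$ vertices. Uniformize it by sending three uniform vertices to $0,1,\infty$. Then the normalized degree measure and a constant multiple of $N^{-1/4}d$ converge, as in Theorem 1, to the unit-area $\sqrt{8/3}$-LQG sphere with three area-sampled points at $0,1,\infty$. Jointly, the conditional law of the walk from the root, sped up by $|M_N|$, converges to that of Liouville Brownian motion with the same $\sigma$, started from an area-sampled point.*

By scale invariance it suffices to treat integer $n$. We do not compute $\sigma$.

### Previous work

The metric limits are due to Le Gall and Miermont [LG, Mi], and their identification with LQG to Miller and Sheffield [MS]. Convergence of an embedding is known in the following cases:

- the Cardy embedding of uniform triangulations [HS];
- mated-CRT maps [GMS2], including the timed walk [BGw];
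- tree-weighted maps, under the Tutte embedding with the walk modulo time change [Ho], and under circle packing and uniformization [HY];
- FK-weighted maps under flag uniformization, including uniform maps with unrestricted degrees [O1];
- circle packings of uniform simple triangulations [HWWM].

The timed walk has also been treated for FK–Ising and tree-weighted maps [O2]. Both ensembles are self-dual.

On uniform triangulations and quadrangulations, the known results for the walk are recurrence [GN], subdiffusivity [BC] and, for loopless triangulations, the spectral dimension and displacement exponent [GM, GH]. To my knowledge Theorems 1–3 are new, and no scaling limit of the walk on these maps was known.

### Method

The proof uses neither a mating-of-trees encoding nor self-duality of the map.

1. Peeling cuts $M$ into exactly independent annuli (§3). This gives good annuli around every point of the limit (§4).
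2. Regluing an annulus with a twist shows that the limit has no preferred direction (§5). Theorem 1 follows (§6).
3. Mass transport gives a discrete KPZ bound for areas (§7). This compares arbitrarily distant scales and yields a single constant $\sigma$ (§8).
4. A bound on traps identifies the clock (§9).

Peeling by layers goes back to [A]. Lemma 7 is in the spirit of [HK]. The use of [GMS1] in (I3) below also appears in [HWWM]. Lemma 12 follows the localization method of Γ-convergence [DM], which is also used in [O2].

## 2. Inputs

Constants $c,C$ may change from line to line.

**(I1) Metric limit.** $(M,d_n,\mu_n,o)$ converges in law to $(\mathbb C,D,\mu,0)$ in the local Gromov–Hausdorff–Prokhorov topology [Bu, CL1, W, MS]. Likewise $M_N$ converges to the LQG sphere [LG, Mi, Bu, MS].

These results are stated for counting measure. Degree measure has the same limit up to a constant. Indeed, by Euler's formula, corners and vertices of a union of faces with $\ell$ boundary edges are proportional up to $O(\ell)$. By pigeonhole, every set of diameter $O(2^n)$ has an $o(2^n)$-neighbourhood with $\ell=o(16^n)$.

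**(I2) Regularity** [DS, MS, GMS1]. $D$ is a proper geodesic metric inducing the usual topology. Up to dilation, $(\lambda D,\lambda^4\mu)$ has the law of $(D,\mu)$. For deterministic $c,C$, almost surely, locally uniformly in $z$ and for small $r$,
$$B(z,r^C)\subset B_D(z,r),\qquad r^C\le\mu(B(z,r))\le r^c .$$

**(I3) Conformal structure.** Random walk on the Poisson–Voronoi tessellation of the cone or sphere converges to Brownian motion modulo time change, in probability and locally uniformly in the starting point [GMS1, Theorem 1.1].

Along a deterministic sequence of intensities the convergence is almost sure. The tessellation is defined locally from $(D,\mu)$. So, in any coupling of two such surfaces, almost surely *every measure-preserving, locally isometric homeomorphism between connected open subsets is conformal or anticonformal*, because it preserves Brownian paths.

**(I4) Peeling** [A, AC, CL2]. Start from the root edge, together with the finite region it bounds if it is a loop. Each step reveals the face behind a chosen boundary edge and any finite regions it cuts off. The *size* of the boundary is its length for triangulations and half its length for quadrangulations. For every peeling rule:

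- Given the past, the unexplored map is a uniform infinite map of a polygon. Its law is invariant under rerooting along the boundary.
- The size increases by at most one per step.
- A step cuts off a Boltzmann map of perimeter $k$ with probability at most $Ck^{-5/2}$.
- The law of the size and volume processes does not depend on the rule. On time scale $m$, divided by $m^{2/3}$ and $m^{4/3}$, they converge. The limiting size has no positive jumps and tends to infinity [CL2, Theorem 1 and §6].

The number of maps of a $q$-gon with $v$ inner vertices is asymptotic to $C(q)\rho^vv^{-5/2}$. Uniformly in $q$ and $v\geq 1$, it is at most
$$C\cdot C(q)\rho^vv^{-5/2}.\tag{1}$$
For triangulations see [CL3, Lemma 1]. For quadrangulations, bound the binomial coefficient in the exact formula of [BG] by the central one. Hence the volume of a Boltzmann map of perimeter $k$ has $a$-th moment $O(k^{2a})$ for $1\le a<3/2$.

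**(I5) Mass transport.** $M$ is unimodular when rooted at corners. In particular, for $F\ge0$, summing over corners,
$$\mathbb E\Big[\mathbf 1_{|\mathrm{Ball}(o,2r)|\le V}\sum_{x\in\mathrm{Ball}(o,r)}F(M,x)\Big]\le V\,\mathbb E F(M,o).\tag{2}$$

**Annuli.** Normalize so that $\{1<|z|<e^m\}$ has modulus $m$. Moduli are superadditive. We use three classical facts about an annulus of modulus $m$ separating $z$ from $\infty$.

- **(A1)** It contains a round annulus centred at $z$ of modulus $m-C$, if $m>C$.
- **(A2)** Suppose $m\ge\delta$. On the core curve, $|w-z|$ equals some $r$ up to a factor $C(\delta)$, and the annulus has area at least $c(\delta)r^2$. The diameter of the bounded complementary component is at most $C(\delta)$ times its distance to the other one.
- **(A3)** A continuous function with Dirichlet integral $E$ has oscillation at most $(2\pi E/m)^{1/2}$ on some essential loop.

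## 3. Independent layers

For $j\ge1$, let $\tau_j$ be the first time the size equals $4^j$. Let $K_j$ be the disk explored by then and $\gamma_j$ its boundary. Put $\tau_0=0$ and $\gamma_0=\{o\}$.

We use the following rule. At time $\tau_j$, choose a uniform root edge on $\gamma_j$. Until $\tau_{j+1}$, always peel an edge at a boundary vertex closest to $\gamma_j$. Break ties using only that root edge and what has been revealed since $\tau_j$. Begin with the face of the root corner, so that this face lies in $K_1$.

The *layer* $\Lambda_j$ is the region between $\gamma_j$ and $\gamma_{j+1}$, with its root edges. By (I4), **the layers are independent**. Let $t_j=d(\gamma_j,\gamma_{j+1})$. Let $\mathrm{mod}(i,k)$ be the modulus of the annulus between $\gamma_i$ and $\gamma_k$, or $0$ if they meet.

While $\Lambda_j$ is explored, all boundary vertices have distance to $\gamma_j$ in $[t,t+2]$, where $t$ is the current minimum. Hence every vertex of $\gamma_j$ is at distance $\sum_{i<j}t_i+O(j)$ from $o$.

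**Lemma 1.**

(a) $\mathbb P(t_j>\lambda2^j)\le Ce^{-c\lambda}$.

(b) $\lim_{\delta\to0}\limsup_j\mathbb P(t_j<\delta2^j)=0$.

(c) $\mathbb E|K_j|^{5/4}\le C16^{5j/4}$.

*Proof.* (a) We claim that from any state of size less than $4^{j+1}$, with probability at least $1/2$, size $4^{j+1}$ is reached within $C8^j$ steps and $t$ grows by at most $C2^j$.

Peel a fresh map until it has the given size. This happens before size $4^{j+1}$ with probability at least $c$. Then continue with the given rule. By (I4), with probability close to one, size $4^{j+1}$ is reached within $C8^j$ steps and with volume at most $C16^j$. If $t$ grew by more than $C'2^j+2$, the explored region would contain $\mathrm{Ball}(o,C'2^j)$. By (I1) this is unlikely for large $C'$. This proves the claim.

Iteration gives (a), and also exponential tails for $\tau_j/8^j$.

(b) At most $2\cdot4^{j+1}$ boundary vertices are at distance $t$, and no new ones appear. Within two steps one of them is swallowed with probability at least $c$. So the expected time until either $t\ge\delta2^j$ or the layer ends is at most $C\delta8^j+C4^j$. By (I4), $(\tau_{j+1}-\tau_j)/8^j$ is bounded below in probability.

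(c) Before $\tau_j$, the volume added in one step has conditional mean at most $C2^j$ and conditional $5/4$-th moment at most $C4^j$. Burkholder's inequality for nonnegative adapted sums bounds the moment by $C\,\mathbb E(2^j\tau_j)^{5/4}+C4^j\,\mathbb E\tau_j$. ∎

## 4. Subsequential limits

We work with one of two energies, viewed as a measure $\mathcal E(u;\cdot)$ on $M$. The first is the Dirichlet integral. The second is the graph energy $\sum_{xy}(u(x)-u(y))^2$, where each edge spreads half its contribution uniformly over the face on either side. "Harmonic" refers to the energy in use. Sections 4 and 5 apply to both.

Random maps $\pi_n:M\to\mathbb C$, defined jointly with the layers, are *admissible* if they can be coupled with $(D,\mu)$ to be an approximation in probability. They exist by (I1). We write $u_n\to f$ when $u_n-f\circ\pi_n\to0$.

Let $V$ be a finite union of rational disks, $f\in C(\overline V)$, and $\nu$ a finite measure. Define
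$$\Delta_n(V,f,\nu)=\inf_u\Big\{\sup_{\pi_n^{-1}V}|u-f\circ\pi_n|+\mathrm{dist}\big((\pi_n)_*\mathcal E(u;\cdot),\nu\big)\Big\}.$$
The infimum is over $u$ harmonic on $\pi_n^{-1}V$, and $\mathrm{dist}$ metrizes vague convergence on $V$.

Pass to a subsequence and a Skorokhod coupling in which, almost surely:

- $\pi_n$ is an approximation;
- $d_n(o,\gamma_{n+j})\to s_j$ for all $j\in\mathbb Z$;
- every $\Delta_n(V,f,\nu)$ converges. This is possible since $\Delta_n$ is $1$-Lipschitz on a separable space.

We may also record limits in $[0,\infty]$ of countably many functions of single layers. The resulting data $\mathbf X$ are called a *limit*. We pass freely to further subsequences and joint limits. The events considered below are analytic sets or their complements, hence measurable after completion.

A pair $(f,\nu)$ on an open set $U$ is *realized* if $\Delta_n(V,f,\nu)\to0$ for all $V\Subset U$. This is a property of $\mathbf X$. **It can be checked along any subsequence, even one depending on the outcome.**

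### Limiting annuli

Let $H(z)$ be the supremum, over paths from $z$ to $\infty$, of the minimum of $D(0,\cdot)$ on the path. The function $H$ is $1$-Lipschitz for $D$ and is nonincreasing along geodesics to $0$. The sets $\{H\le s\}$ and $\{H<s\}$ are bounded and connected, with connected complements in the sphere. Hence
$$\Omega_{i,k}=\{s_i<H<s_k\}$$
is an annulus around $0$.

A path in $\mathbb C$ can be followed up to $o(1)$ by the image of a path in $M$, and conversely: join the points of a fine chain by geodesics. We call this *lifting*. It shows that the discrete version of $H$ converges to $H$ locally uniformly. Thus compact subsets of $\{H<s_j\}$ eventually lift inside $\gamma_{n+j}$, and compact subsets of $\{H>s_j\}$ lift outside it. Also $\pi_n(K_{n+j})$ accumulates only in $\{H\le s_j\}$.

Lemma 1 and scale invariance give, uniformly in $j$ and in the limit,
$$\lim_{\delta\to0}\mathbb P\big(\mathrm{mod}\,\Omega_{j,j+1}<\delta\ \text{ or }\ s_{j+1}-s_j<\delta2^j\big)=0.\tag{3}$$

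### Copies

Suppose several layered maps with laws absolutely continuous with respect to that of $M$ are coupled. Equip each, conditionally independently, with its own $\pi_n$, sampled from the same conditional law. Then take a joint limit.

An *isomorphism* is a conformal or anticonformal homeomorphism preserving realized pairs. An event concerning $\Omega_{i,k}$ is *intrinsic* if it is invariant under isomorphism. It may also involve the recorded functions of these layers.

**Lemma 2.**

(a) If two copies share the layers $n+i,\dots,n+k-1$, the identity on these layers subconverges to an isomorphism between their annuli $\Omega_{i,k}$. The same holds for a shared disk $K_{n+j}$, and for one map with two different roots.

(b) Intrinsic events of disjoint stacks of layers are independent.

(c) Let $x$ be a uniform corner of $\mathrm{Ball}(o,R2^n)$, with its own layers. On an event whose probability tends to $1$ as $L\to\infty$, the limit rooted at $x$ has law at most $L^2$ times that of $\mathbf X$. The event does not depend on $x$.

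*Proof.* (a) Up to $o(1)$, the shared layers determine the discrete version of $H-s_i$ on them. Away from their boundary they also determine small distances and the measure. By Arzelà–Ascoli, the correspondence subconverges to a measure-preserving, locally isometric homeomorphism. Apply (I3). Harmonic functions and energies on the shared part agree, so realized pairs are preserved.

(b) For each stack, form a copy that keeps this stack and resamples all other layers. These copies are independent, so their limits are independent. Apply (a).

(c) Use the event $\{|\mathrm{Ball}(o,R2^n)|\ge16^n/L,\ |\mathrm{Ball}(o,2R2^n)|\le L16^n\}$ and (2). ∎

For every integer $R$ we include an independent sequence of corners as in (c). Call them *auxiliary roots*. Each has its own $H$, $s_j$ and annuli.

**Lemma 3 (covering).** There are constants $T\in\mathbb N$, $p_0>0$ and $L_0$ such that the following holds in every limit. For $j\in T\mathbb Z$, let $F_j$ be an intrinsic event of the *block* $\Omega_{j,j+T}$. Suppose $\mathbb P(F_j)\le p_0$ for all sufficiently negative $j$.

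Then almost surely, for every $z$, every $\varepsilon>0$ and every finite measure $\nu\ge\varepsilon\,\mathrm{Leb}$ near $z$, there are arbitrarily small radii $r<r'\le L_0r$ and a block of an auxiliary root such that:

1. $F_j$ fails for this block;
2. $\overline B(z,10r)\subset\{H<s_j\}$ and $\{H\le s_{j+T}\}\subset B(z,r')$;
3. the block contains a round annulus of ratio $10$ centred at $z$;
4. $\nu(\overline B(z,r'))\le L_0\,\nu(B(z,r))$.

*Proof.* By (I2) and Borel–Cantelli there is a constant $b$ with the following property. For large $k$, the first $2^{bk}$ auxiliary roots are $2^{-3k}$-dense, for $D$, in $B_D(0,R-1)$.

Call a layer *defective* if the event in (3) occurs. For $k\in T\mathbb N$, call a root *$k$-good* if $s_{-k}\le2^{-k/2}$ and, among indices in $[-2k,-k)$, at most $1/20$ of the layers are defective and at most $1/10$ of the blocks satisfy $F_j$.

First choose $\delta$ small. Next choose $T$ so that, by (A1), modulus $\delta T/2$ forces a round annulus of ratio $11$. Finally choose $p_0$ small. By Lemmas 1(a) and 2(b), these choices can be made so that a root fails to be $k$-good with probability $O(2^{-(b+1)k})$. By Lemma 2(c), for large $k$ the first $2^{bk}$ roots are all $k$-good.

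Take such a root within $D$-distance $2^{-3k}$ of $z$. At least $4/5$ of its blocks avoid $F_j$ and have at most half their layers defective. Discard the innermost of these. The others, numbering $N\ge k/(2T)$, surround $B_D(z,2^{-3k})$. The $i$-th contains $\{r_i<|w-z|<11r_i\}$, where $2^{-Ck}\le r_1<\dots<r_N=o(1)$.

Telescoping gives, for large $k$,
$$\prod_{i=2}^{N-2}\frac{2r_{i+1}}{r_{i-1}}\cdot\frac{\nu(\overline B(z,2r_{i+1}))}{\nu(B(z,r_{i-1}))}\le2^{C'k}.$$
So some factor is at most a constant $L_0$. Take that block, with $r=r_{i-1}$ and $r'=2r_{i+1}$. ∎

## 5. There is no preferred direction

A *type* is a positive definite matrix $A$, or the isolated symbol $0$. It is *anisotropic* unless it is a positive multiple of the identity.

For a matrix $A$, let $\mathcal P_A$ consist of the pairs $(f,\nabla f\cdot A\nabla f\,dz)$, where $f$ is a polynomial of degree at most $2$ with $\operatorname{div}(A\nabla f)=0$. Let $\mathcal P_0=\{(\operatorname{Re}z,0)\}$.

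A *flat chart of type $A$* is an injective conformal or anticonformal map from a domain into $\mathbb C$ that pulls back every pair of $\mathcal P_A$ to a realized pair.

A point $z$ *has type $A$* if the following holds for some $\theta$. Every pair of $\mathcal P_A$ is a limit on $\{|w|<10\}$, as $r\to0$, of realized pairs read in the coordinate $w=e^{i\theta}(\cdot-z)/r$.

**Lemma 4 (zooming in).** Suppose that for every neighbourhood of a type $A$, with positive probability some point has a type in that neighbourhood. Then some limit has a flat chart of type $A$ with positive probability.

*Proof.* Fix a dense sequence in $\mathcal P_A$. Let $F_j^m$ be the following intrinsic event: the block $\Omega_{j,j+T}$ contains an essential annulus with a chart onto $\{1<|w|<10\}$, in which the first $m$ pairs are within $1/m$ of realized pairs. By Lemma 3, items 1 and 3, there is $j=j(m)$ with $\mathbb P(F_j^m)>p_0$.

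Choose $n=n(m)$ very large. Regard $n+j$ as the new scale and dilate $\pi_n$ accordingly. By scale invariance this gives an admissible sequence. With probability at least $p_0/2$ there is a chart as above in which, on $\{2<|w|<9\}$, the first $m$ pairs are within $2/m$ of harmonic functions on $M$ and their energies. By Lemma 1 we can also require that its domain lie in a fixed annulus $\{1/R<|z|<R\}$.

Take a limit of the new sequence. With probability at least $p_0/2$ the event occurs infinitely often. The inverse charts form a normal family. Their images wind around $B(0,1/R)$, so any subsequential limit is univalent. Its inverse is a flat chart. ∎

**Lemma 5 (rigidity).** If $A$ is anisotropic, then in every limit there is almost surely no flat chart of type $A$.

*Proof.* Rotating, assume $A$ is diagonal or $0$.

*Step 1. Two flat charts of type $A$ on one domain differ by a similarity preserving horizontal lines.*

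Suppose $A\ne0$. Linear combinations of realized functions have no strict local extremum. So every realized $C^2$ function solves $\operatorname{div}(A\nabla f)=0$ in each flat chart. Otherwise, subtracting a polynomial from $\mathcal P_A$ would create a strict extremum.

Apply this to the quadratic polynomials of the other chart that are critical at a given point. The derivative of the transition map must preserve $A$ up to a scalar. That derivative is a similarity, so it preserves the horizontal direction.

Suppose $A=0$. If the real parts of the two charts had independent gradients somewhere, they would form a local diffeomorphism there. It is approximated by maps $M\to\mathbb R^2$ with energy tending to $0$. Lift a small circle to a loop inside a small disk $K_{n+j}$ of an auxiliary root. By winding number, the image of that disk covers a fixed open set. But its area is bounded by a constant times the energy, a contradiction. So the horizontal direction is again preserved.

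A holomorphic function with real derivative is affine. This proves Step 1.

*Step 2. Regluing.* Suppose flat charts exist with positive probability. By Lemma 2(c), one exists near $0$ with positive probability. So for some $j$ the following event $E$ has positive probability: there is a flat chart on a disk containing $\{H\le s_{j+1}\}$.

Put $M^0=M$. For $m\ge1$, cut along $\gamma_{n+j}$ and reglue after an independent uniform rotation $U_m$, obtaining $M^m$. The root of $\gamma_{n+j}$ moves with the outside. Since that root was uniform, $(M^m)_{m\ge0}$ is exchangeable.

Take a joint limit, with events $E_m$ and charts $\psi_m$. The radius $s=s_j$ is common to all copies. By de Finetti's theorem, almost surely on $E_0$ the indices $m$ for which $E_m$ holds have a density $\vartheta>0$.

Put $\Gamma_m=\psi_m(\partial\{H^m>s\})$, a continuum surrounding an open set. For $w\in\mathbb C$, let $\beta_m(w)$ be the distance from $\operatorname{Re}w$ to the midpoint of the interval $\operatorname{Re}\Gamma_m$, divided by the length of that interval.

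Each point of $\partial\{H>s\}$ is at distance $s$ from $0$, and its geodesic to $0$ immediately enters $\{H<s\}$. Therefore $\psi_m(\{H^m<s\})$ has the same closed convex hull as $\Gamma_m$.

On $E_0\cap E_m$, Lemma 2(a) gives one isomorphism on $\{H<s\}$ and another on $\Omega_{j,j+1}$. By Step 1, both are similarities preserving horizontals when read in the charts. Both send the convex hull of $\Gamma_0$ to that of $\Gamma_m$. So **both carry $\beta_0$ to $\beta_m$**.

*Step 3. The contradiction.* Let $y\in\Omega_{j,j+1}$ be a rational point of copy $0$ with $D(0,y)<s_{j+1}$. From a vertex approximating $y$, take a shortest path to $\gamma_{n+j}$, ending at $v_n$. We may assume that, in copy $0$,
$$\pi_n(v_n)\to\xi_y,\qquad \pi_n(v_n+U_m)\to\xi_{y,m}.$$
Since $D(y,\xi_y)=D(0,y)-s$, the points $\xi_y$ are dense in $\partial\{H>s\}$. So $\beta_0(\psi_0\xi_y)$ takes infinitely many values.

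Given copy $0$, for each $y$ the points $(\xi_{y,m})_{m\ge1}$ are independent. Their common law $\lambda$ is the limit of uniform measure on $\gamma_{n+j}$, which does not depend on $y$.

In $M^m$, the same outside path ends at the inside vertex $v_n+U_m$. Approach this endpoint along the outside path, and also along its geodesic to $o$ inside $K_{n+j}$. On $E_0\cap E_m$, Step 2 gives
$$\beta_0(\psi_0\xi_{y,m})=\beta_0(\psi_0\xi_y).$$
By the law of large numbers, $\lambda$ gives mass at least $\vartheta$ to each of infinitely many disjoint closed level sets of $\beta_0\circ\psi_0$. This is impossible. ∎

The space of types is second countable. So Lemmas 4 and 5 give:
$$\text{in every limit, almost surely no point has an anisotropic type.}\tag{4}$$

## 6. Proof of Theorem 1

We first record a construction valid for both energies.

**Lemma 6 (patching).** Let $B_i=B(z_i,r_i)$ be finitely many disks whose triples cover a neighbourhood of $\overline V$. Let $0\le\chi_i\le1$ equal $1$ on $3B_i$ and $0$ outside $LB_i$. Let $\omega_i>0$ bound the oscillation of $f$ on $2LB_i$. Then there is $u$ with
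$$\sup_V|u-f|\le3\max_i\omega_i,\qquad \mathcal E(u;V)\le16\sum_i\omega_i^2\,\mathcal E(\chi_i).$$
For the graph energy we assume the mesh is sufficiently small.

*Proof.* At each point, take the maximum of $f(z_i)+2\omega_i(2\chi_i-1)$ over those $i$ for which the point lies in $2LB_i$. This maximum exceeds $f$, so it is attained only by indices with $\chi_i>0$. Hence each gradient or edge increment of $u$ is bounded by that of some $4\omega_i\chi_i$. ∎

For the rest of this section, $\mathcal E$ is the Dirichlet integral.

**Lemma 7.** Let $a_n>0$ satisfy $\mathbb P(\mathrm{mod}\,\Lambda_{n+j}<a_n)\le p_0$ for each $j\le0$ and all large $n$. Almost surely the following holds.

Let $U$ be a domain. Let $u_n$ be continuous on $\pi_n^{-1}U$, with energy $O(a_n)$. Suppose $u_n$ attains its maximum and minimum on the boundary of every Jordan domain whose image has diameter below some fixed positive number. Then, after subtracting constants, a subsequence converges locally uniformly to a continuous $f\in H^1_{\rm loc}(U)$ with
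$$\int_U|\nabla f|^2\le C\limsup_n\mathcal E(u_n)/a_n .$$

*Proof.* Apply Lemma 3 with $F_j=\{\lim\mathrm{mod}(\Lambda_{n+j})/a_n<1\}$. Each $z$ is then surrounded by arbitrarily many small disjoint layers of modulus at least $a_n/2$. One of them carries a small fraction of the energy. By (A3) and the maximum principle, $u_n$ is asymptotically equicontinuous at $z$.

Extract a limit $f$, and a vague limit $\nu$ of $(\pi_n)_*\mathcal E(u_n;\cdot)/a_n$. Apply Lemma 3 to $\nu'=\nu+\varepsilon\,\mathrm{Leb}$. Every $z$ has arbitrarily small radii $r$ with
$$\big(\mathrm{osc}_{B(z,10r)}f\big)^2\le C\nu(\overline B(z,r'))\le C\nu'(B(z,r)).$$
Given $V\Subset U$, choose finitely many disjoint such disks $B(z,r)$ whose triples cover $\overline V$. Lemma 6, with Euclidean cutoffs and $L=5$, gives uniform approximations of $f$ on $V$ with energy at most $C\nu(U)+O(\varepsilon)$. Use lower semicontinuity and let $\varepsilon\to0$. ∎

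**Proposition 8.** $\lim_{\delta\to0}\limsup_j\mathbb P(\mathrm{mod}\,\Lambda_j<\delta)=0$.

*Proof.* Fix $p\in(0,p_0]$ and let $a_j$ be a $p$-quantile of $\mathrm{mod}\,\Lambda_j$. By Lemma 1(b), $a_j>0$ for $j\ge j_0$. Suppose $\liminf a_j=0$. Take a limit along scales with $a_n=\min_{j_0\le j\le n}a_j\to0$. Then Lemma 7 applies. With probability at least $p$ we have $\lim\mathrm{mod}(\Lambda_n)/a_n\le1$. Work on this event.

Map $\Lambda_n$ conformally to a cylinder, and let $\theta_n$ be the angular coordinate. Its energy is $2\pi\,\mathrm{mod}\,\Lambda_n=O(a_n)$. It has harmonic branches on the small disks $K_{n+j}$ of auxiliary roots. By Lemma 7, $e^{i\theta_n}$ subconverges on $\Omega_{0,1}$ to a function that is locally $e^{i\theta}$, with $\theta$ continuous and in $H^1_{\rm loc}$.

The limit is not constant. Indeed, the peeling boundary halfway through $\Lambda_n$ is an essential loop whose image stays in a compact subset of $\Omega_{0,1}$. On it, $e^{i\theta_n}$ takes every value of modulus one.

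A continuous planar $H^1$ function satisfying the maximum and minimum principles is differentiable almost everywhere [R, Chapter VI, §4]. So $\theta$ has a nonzero derivative at some point. Since $a_n\to0$, the pair $(\theta,0)$ is realized. That point therefore has type $0$, contradicting (4). ∎

By independence, $\sum_j\mathrm{mod}\,\Lambda_j=\infty$ almost surely. So $M$ is conformally equivalent to $\mathbb C$ (compare [GR]). Lemma 7 now holds with $a_n$ a positive constant.

**Proposition 9.** In any limit, let $\Phi_n:M\to\mathbb C$ be conformal, with $\Phi_n(o)=0$ and $\Phi_n(x_n)=1$, where $\pi_n(x_n)\to1$. Almost surely, every subsequence of $\Phi_n$ has a further subsequence converging locally uniformly to $z$ or to $\bar z$.

*Proof.* Let $y_n,y_n'$ have images converging to distinct points. Put
$$a=|\Phi_n(y_n)-\Phi_n(y_n')|,\qquad b=\sup_{\pi_n^{-1}B(0,R)}|\Phi_n-\Phi_n(y_n)| .$$
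We claim that $b/a$ is bounded. Otherwise, truncate
$$\log\big(|\Phi_n-\Phi_n(y_n)|/a\big)\big/\log(b/a)$$
to $[0,1]$. Along a subsequence its energy tends to $0$. Its superlevel sets are connected and unbounded. Its closed sublevel sets are connected and contain both $y_n$ and $y_n'$. So Lemma 7 applies and the limit is constant. This is absurd, since the function takes values near $0$ and $1$ in a bounded region.

The claim shows that $\Phi_n$ is locally bounded, and hence has locally bounded energy. By Lemma 7 it subconverges to a continuous $\Phi\in H^1_{\rm loc}$. By the claim again, $\Phi$ is injective.

Lifting circles and using winding numbers gives $\pi_n\circ\Phi_n^{-1}\to\Phi^{-1}$ locally uniformly on $\Phi(\mathbb C)$. So for each harmonic polynomial $P$, the pullback by $\Phi$ of $(P,|\nabla P|^2dz)$ is realized.

The map $\Phi$ is differentiable almost everywhere. Let $J$ be its derivative at such a point. If $J$ is invertible, blowing up the preceding pairs shows that the point has type $|\det J|(J^{\mathsf T}J)^{-1}$. If $J$ has rank one, the blown-up images have area tending to $0$, so the point has type $0$.

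By (4), $J$ is zero or a similarity. The Jacobian of a homeomorphism does not change sign. By Weyl's lemma, $\Phi$ or $\overline\Phi$ is entire. It is injective and fixes $0$ and $1$, so it is the identity. ∎

Both $\varphi_n$ and the cone are normalized by the mass of the unit disk. Proposition 9 therefore gives $\varphi_n-S_n\pi_n\to0$ in probability, for some random $S_n\in O(2)$. The laws of the embedded map and of the cone are both $O(2)$-invariant, by mirror symmetry. Applying an independent Haar element of $O(2)$ to both sides gives the required coupling. **Theorem 1 is proved.** ∎

From now on every admissible $\pi_n$ is a conformal isomorphism, and we use it to identify $M$ with $\mathbb C$. The construction in Lemma 4 preserves this class.

## 7. A discrete KPZ bound

Points that are typical for Lebesgue measure are atypical for the volume of the map. The following estimate controls this bias uniformly over all scales.

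**Proposition 10.** For $1\le i\le k$, $\ \mathbb E\,e^{-2\,\mathrm{mod}(i,k)}\le C16^{i-k}$.

*Proof.* Fix a large integer $h$ and then a small $\delta$. Let $I_l$ be the following event, which depends on the layers up to $l$:

- $\Lambda_{l-h}$ and $\Lambda_l$ have modulus at least $\delta$, and $\mathrm{mod}(l-h,l+1)\le1/\delta$;
- $K_{l-h+1}\subset\mathrm{Ball}(o,2^{l-h/2})$ and $\mathrm{Ball}(o,2^{l-h/2+2})\subset K_l$;
- $|K_l|\le16^l/\delta$.

Let $O_l$ be the following event, which depends on the layers from $l$ on:

- $\Lambda_l$ and $\Lambda_{l+h}$ have modulus at least $\delta$, and $\mathrm{mod}(l,l+h+1)\le1/\delta$;
- $t_{l+h-1}>2^{l+h/2+1}$;
- at least $\delta16^l$ corners of $\Lambda_{l+1}$, called *receivers*, are joined to every vertex of $\gamma_{l+1}$ by paths shorter than $2^{l+h/2}$ that avoid $K_l$.

By Lemma 1, Theorem 1 and lifting, we can make both events have probability at least $127/128$ for large $l$.

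Fix $i\le k$, both large. Give every corner its own layers. Each corner $x$ satisfying $I_i\cap O_k$ sends to each of its receivers $x'$ the mass
$$\frac{\mathrm{Area}\,\Lambda_{i-h}(x)}{\mathrm{Area}\,\mathrm{Ball}^\bullet(x',2^{k+h/2})}.$$
Areas are Euclidean. The set $\mathrm{Ball}^\bullet$ is the union of the faces meeting the ball, with finite holes filled. It contains $K_{k+1}(x)$ and is contained in $K_{k+h}(x)$.

By $I_i$, a given face lies in $\Lambda_{i-h}(x)$ for at most $16^i/\delta$ senders $x$. So each corner receives at most $16^i/\delta$.

Let $r_l$ be the radius of the core curve of $\Lambda_l(x)$, as in (A2). For layers $l\le l'$ of modulus at least $\delta$, we have $r_{l'}/r_l\le Ce^{\mathrm{mod}(l,l'+1)}$. By (A2), a sender therefore sends at least
$$c16^k(r_{i-h}/r_{k+h})^2\ge c16^ke^{-2\,\mathrm{mod}(i,k+1)}.$$
Mass transport gives $\mathbb E[e^{-2\,\mathrm{mod}(i,k+1)};I_i\cap O_k]\le C16^{i-k}$.

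Call $\Lambda_l$ *good* if $\mathbb P(I_l\mid\Lambda_l)$ and $\mathbb P(O_l\mid\Lambda_l)$ are both at least $1/2$. This fails with probability at most $1/32$. Given the layers $i,\dots,k$, the events $I_i$ and $O_k$ are independent. Hence
$$\mathbb E[e^{-2\,\mathrm{mod}(i,k+1)};\ \Lambda_i,\Lambda_k\text{ good}]\le C16^{i-k}.$$

Now decompose according to the first and last good indices $i'\le k'$ in $[i,k]$. Independence gives
$$\mathbb E e^{-2\,\mathrm{mod}(i,k+1)}\le32^{i-k}+C\sum_{i'\le k'}32^{-(i'-i)-(k-k')}16^{i'-k'}\le C16^{i-k}.$$
Small $i$ follows by monotonicity. ∎

Let $f_x$ be the face of a corner $x$.

**Corollary 11.** For every $R,\eta>0$ there are a constant $C$ and events $W_n$ with $\liminf\mathbb P(W_n)\ge1-\eta$, such that the following holds. For all fixed $1\le i\le k$ and every $[0,1]$-valued function $F$ of the layers $i,\dots,k-1$,
$$\limsup_n\mathbb E\Big[\mathbf 1_{W_n}\sum_{x\in B(0,R)}(\operatorname{diam}f_x)^2F(x)\Big]\le C16^{k-i}\,\mathbb EF.$$

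*Proof.* Let $\kappa$ be the least $l<n$ with $t_l>2^{(n+l)/2}$, or $n$ if there is none. Then $\gamma_\kappa(x)$ lies within distance $C2^n$ of $x$.

Use Theorem 1 to choose $W_n$ so that all these disks $K_\kappa(x)$ have Euclidean diameter at most $C$, and so that (2) applies with $V=C16^n$. Since $f_x\subset K_1(x)$, (A1) gives $\operatorname{diam}f_x\le Ce^{-\mathrm{mod}(1,\kappa)}$. We read the modulus as $0$ if $\kappa=0$.

By Lemma 1(a), $\mathbb P(\kappa<k)=o(16^{-n})$. Superadditivity, independence and Proposition 10 give
$$\mathbb E[e^{-2\,\mathrm{mod}(1,\kappa)}F;\ \kappa\ge k]\le C\sum_{l=k}^n16^{-i}\cdot\mathbb EF\cdot16^{k-l}\,e^{-c2^{(n-l)/2}}\le C16^{k-i-n}\,\mathbb EF.$$
Apply (2). ∎

## 8. Homogenization of the graph energy

Now $\mathcal E$ is the graph energy. Extend functions on vertices affinely to triangles or bilinearly to squares. By conformal invariance,
$$|\nabla u|^2dz\le C\,\mathcal E(u;\cdot).\tag{5}$$
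The extension of a harmonic function obeys the maximum principle. By (A3), harmonic functions of bounded energy are therefore asymptotically equicontinuous.

**Lemma 12.** There are constants $c,C$ such that in every limit there is almost surely a measurable symmetric matrix field $c\le A(z)\le C$ with the following properties. Write $Q(f;U)=\int_U\nabla f\cdot A\nabla f$, taken to be infinite if $f\notin H^1_{\rm loc}(U)$.

(a) If $u_n\to f$ locally uniformly on $U$, then $\liminf\mathcal E(u_n;U)\ge Q(f;U)$.

(b) If $f$ is continuous and $H^1$ near the closure of a disk $V$, there are $u_n\to f$ uniformly on $V$ with $\mathcal E(u_n;V)\to Q(f;V)$.

(c) The realized pairs are exactly the pairs $(f,Q(f;\cdot))$ with $\operatorname{div}(A\nabla f)=0$.

(d) Almost every $z$ has type $A(z)$, and the realized pairs determine $A$ locally.

*Proof.* Fix an outcome. By a diagonal argument, pass to a subsequence along which, for all open $U$ and continuous $f$,
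$$Q(f;U):=\sup_{V\Subset U,\ \delta>0}\ \liminf_n\ \inf\{\mathcal E(u;V):\sup_V|u-f|\le\delta\}$$
is unchanged when $\liminf$ is replaced by $\limsup$. This functional is lower semicontinuous. It is a quadratic form, because the parallelogram identity passes to the limit. By (5), $Q(f;U)\ge c\int_U|\nabla f|^2$.

*Upper bound.* The effective conductances across the layers $\Lambda_l$ are tight as $l\to\infty$. To see this, use a Lipschitz cutoff at scale $l$ and Corollary 11 with $F=1$.

Apply Lemma 3, with $F_j$ the event that the limiting conductance of $\Lambda_{n+j}$ exceeds a large constant. At every $z$ we obtain arbitrarily small $r$ and cutoffs of energy at most $C$, equal to $1$ on $B(z,10r)$ and to $0$ outside $B(z,L_0r)$. Choose disjoint such disks $B(z,r)$ whose triples cover $\overline V$. Lemma 6 gives
$$Q(f;U)\le C\,\mathrm{Lip}(f)^2\,\mathrm{Area}(U).\tag{6}$$

*Gluing.* For $0\le\chi\le1$, let $\bar\chi$ denote its average on an edge and $\nabla$ the edge increment. Then
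$$\mathcal E(\chi u+(1-\chi)v)\le(1+\varepsilon)\sum\big(\bar\chi|\nabla u|^2+(1-\bar\chi)|\nabla v|^2\big)+C_\varepsilon\sup|u-v|^2\,\mathcal E(\chi).\tag{7}$$
The supremum is taken where $\chi$ varies. By (6), cutoffs of bounded energy exist, so $Q(f;\cdot)$ is subadditive. It is clearly superadditive and inner regular. By the De Giorgi–Letta criterion [DM], it is a measure.

*Representation.* For linear $f=\xi\cdot z$, this measure has a density $\xi\cdot A(z)\xi$ with $c\le A\le C$. For $f\in C^1$, compare $f$ with affine functions on small squares, using (6) and the triangle inequality for $\sqrt Q$. This gives the integral formula. Mollification, lower semicontinuity and the triangle inequality extend it to continuous $H^1$ functions. This proves (a) and (b) along the subsequence.

*Proof of (c).* Let $(f,\nu)$ be realized by $u_n$. By (a), $\nu\ge Q(f;\cdot)$. Take a disk $V$ with $\nu(\partial V)=0$, and $g\in C_c^\infty(V)$. Use (7) to glue the sequence given by (b) for $f+g$ to $u_n$, in a thin collar inside $\partial V$. Minimality of $u_n$ gives $\nu(V)\le Q(f+g;V)$. So $f$ solves the equation and $\nu=Q(f;\cdot)$.

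Conversely, let $f$ solve the equation. Take a sequence as in (b) on a slightly larger set, and replace it inside a smooth domain $V$ by its harmonic extension. The energy does not increase. The new functions are asymptotically equicontinuous up to $\partial V$: every small circle around a boundary point meets the exterior, so (A3) and the maximum principle apply. By (a) and uniqueness of the minimizer, they converge to $f$, and their energy measures converge to $Q(f;\cdot)$.

*Proof of (d).* At a Lebesgue point $z$ of $A$, solve the Dirichlet problem for $A(z+r\,\cdot)$ on $B(0,20)$, with a polynomial from $\mathcal P_{A(z)}$ as boundary data. As $r\to0$, the solutions converge to that polynomial in $H^1$ and locally uniformly. So $z$ has type $A(z)$, and linear data recover $A(z)$ from the realized pairs.

In particular $A$ does not depend on the subsequence. So (a) and (b) hold along the whole sequence. ∎

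By (4), $A(z)=\sigma(z)\,\mathrm{Id}$ almost everywhere. By (d), isomorphisms preserve $\sigma(\cdot)$.

**Proposition 13.** There is a single constant $\sigma$ such that in every limit, almost surely, $\sigma(z)=\sigma$ almost everywhere.

*Proof.* Call $\sigma$ an *essential value* of a limit if, for every $\varepsilon>0$, with positive probability $|\sigma(z)-\sigma|<\varepsilon$ on a set of positive area. Fix an essential value $\sigma$ of one limit. We show that $\sigma(z)\ge\sigma$ in every limit. By symmetry, all essential values then coincide.

*Step 1. In some limit, almost surely $\sigma(\cdot)=\sigma$ near $0$.*

By Lemmas 4 and 12(c), some limit has $\sigma(\cdot)=\sigma$ on an open set with positive probability. By Lemma 2(c), this holds near $0$ with positive probability.

Consider the event that $\sigma(\cdot)=\sigma$ on $\Omega_{j,j+2}$ for all sufficiently negative even $j$. By Lemma 2(b) it is a tail event of an independent sequence, so it has probability one. The same holds for odd $j$. These annuli together cover a punctured neighbourhood of $0$.

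*Step 2. A statement at one finite scale.* For every $\varepsilon>0$ there are $i<k$ and an event $E$ of the layers $i,\dots,k-1$, with $\mathbb P(E^c)\le\varepsilon16^{i-k}$, on which the following holds. Whatever the other layers and the conformal coordinate are, every point of $K_i$ lies in a dyadic square $S\subset K_k$ such that
$$\Big|\int_S\nabla u\Big|\le(\sigma^{-1/2}+\varepsilon)\big(\mathrm{Area}(S)\,\mathcal E(u;S)\big)^{1/2}\quad\text{for all $u$ harmonic in }K_k.\tag{8}$$

Work in the limit of Step 1 and fix a large $L$. By (3) and independence, $\mathbb P(\mathrm{mod}\,\Omega_{j-N,j}\le L)$ decays faster than any exponential in $N$, uniformly in $j$. Choose $N$, and then $j$, so that with probability greater than $1-\varepsilon16^{-N}$ the annulus $\Omega_{j-N,j}$ has modulus greater than $L$ and $\sigma(\cdot)=\sigma$ on it. It suffices to show that on this event the property holds for $i=n+j-N$, $k=n+j$ and all large $n$.

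Suppose not, and choose offending completions, coordinates and points $w_n$. Fix an essential annulus $\Omega'\Subset\Omega_{j-N,j}$ of modulus greater than $L$. By (A1), in the new coordinate $\Omega'$ contains $\{\eta r_n<|w-w_n|<4r_n\}$, where $r_n$ is a power of $2$ and $\eta=Ce^{-L}$. Rescale the dyadic square of side $r_n$ containing $w_n$ to the unit square $S$. We may assume $w_n\to w$.

The transition maps from this round annulus into $\Omega'$ subconverge to a univalent map. So Lemma 12(a) holds on the round annulus, with $Q=\sigma\int|\nabla f|^2$.

Let $u_n$ violate (8), with mean zero on $S$ and $\mathcal E(u_n;S)=1$. By (5), a subsequence converges weakly in $H^1(S)$ and locally uniformly to some $f$. Then
$$\int_S|\nabla f|^2\le C,\qquad \sigma\int_{S\setminus B(w,\eta)}|\nabla f|^2\le1 .$$
Hence $|\int_S\nabla f|\le\sigma^{-1/2}+C\eta$. For large $L$ this is a contradiction.

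*Step 3. Transfer to any limit.* Apply Corollary 11 with $F=\mathbf 1_{E^c}$. On $W_n$, the part of $B(0,R)$ not covered by squares satisfying (8) has expected area at most $C\varepsilon+o(1)$. Since $k$ is fixed, Lemma 1(a) and (2) show that the disks $K_k(x)$, $x\in B(0,R)$, have maximal Euclidean diameter tending to $0$ in probability.

By Markov's inequality, Fatou's lemma and Borel–Cantelli, there is almost surely a subsequence with $\varepsilon\to0$ along which the uncovered area and these diameters tend to $0$. The maximal squares are disjoint.

Let $f$ solve $\operatorname{div}(\sigma(\cdot)\nabla f)=0$ near a closed disk $B$, and realize it by harmonic $u_n$. Sum (8) over the maximal squares in $B$ and use Cauchy–Schwarz. By (5), the rest of $B$ contributes $o(1)$. We get
$$\sigma\Big|\int_B\nabla f\Big|^2\le\mathrm{Area}(B)\int_B\sigma(z)|\nabla f|^2 .$$
Shrink $B$ to a Lebesgue point $z$, using the nearly linear solutions from the proof of Lemma 12(d). This gives $\sigma(z)\ge\sigma$. ∎

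In particular, the harmonic (Tutte) embedding of the part of $M$ in any disk, with boundary values $\varphi_n$, differs from $\varphi_n$ by $o(1)$ uniformly, in probability.

## 9. Proof of Theorem 2

It remains to show that the walk loses no time in traps at intermediate scales. We use two volume bounds:
$$\mathbb P(|\mathrm{Ball}(o,2^l)|>\lambda16^l)\le C\lambda^{-1/5},\qquad \mathbb P(|\mathrm{Ball}(o,2^l)|<16^{l-k})\le C_a2^{-ak}\ \text{ for all }a.\tag{9}$$

For the first, Lemma 1(b) and independence give $\mathrm{Ball}(o,2^l+1)\subset K_{l+k}$ except with probability $C2^{-k}$. Apply Lemma 1(c) and take $32^k\approx\lambda$.

For the second, we may assume $k\le l$. By (I1) and Lemma 1, if $\delta$ is small and $j$ is large, then with probability close to one $\Lambda_j$ has $\delta16^j$ corners within distance $t_j$ of $\gamma_j$. Except with probability $C_a2^{-ak}$, this holds for some $j\in[l-2k/3,l-k/3]$, and by Lemma 1(a) these corners lie in $\mathrm{Ball}(o,2^l)$.

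Let $\rho_j$ be the least Euclidean diameter of a graph path from $o$ to graph distance $2^j$.

**Lemma 14.** For $1\le m\le j/2$, $\ \mathbb P\big(\log(\rho_{j+1}/\rho_j)>C2^m\big)\le C2^{-cm}$.

*Proof.* Assume $m$ is large. Each assertion below fails with probability at most $C2^{-cm}$. By (9), $|\mathrm{Ball}(o,2^{j+4})|\le16^{j+m/50}$.

*All small balls have large volume.* Put $v_l=16^{\,l-(j-l)/20}$. By (2), (9) and Markov's inequality, for all $l\le j-m/100$, fewer than $v_{l-1}$ corners $x\in\mathrm{Ball}(o,2^{j+3})$ have $|\mathrm{Ball}(x,2^{l-1})|<v_l$. It follows that
$$|\mathrm{Ball}(y,2^l)|\ge v_l\quad\text{for all }y\in\mathrm{Ball}(o,2^{j+2}),\ l\le j-m/100 .\tag{10}$$
Indeed, this is trivial when $v_l\le1$. If it holds for $l-1$, then $\mathrm{Ball}(y,2^{l-1})$ contains a nonexceptional corner, which proves it for $l$.

*All small balls contain a good corner.* Put $l=j-m$ and $l'=l+\lceil m/20\rceil$. Call a corner $x$ *good* if its layers satisfy:

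- for some $l\le a<b<l'$, we have $t_a>2^{l+2}$ and $\mathrm{mod}\,\Lambda_b\ge\delta$;
- $\gamma_{l'}$ lies within distance $2^{j-4}$ of $x$;
- $|K_{l'}|<16^{j-m/50}$.

For a small fixed $\delta$, Lemma 1, Proposition 8 and independence bound the failure probability by $C16^{-1.15m}$. For the third condition we use $\frac54\cdot0.93>1.15$. By (2), fewer than $16^{j-1.1m}$ corners of $\mathrm{Ball}(o,2^{j+3})$ are not good. By (10), every ball $\mathrm{Ball}(y,2^l)$ with $y\in\mathrm{Ball}(o,2^{j+1})$ contains a good corner $x$. This ball is then surrounded by $\Lambda_b(x)$.

*Chaining.* Let $P$ be a path from $o$ to distance $2^j$. One of its endpoints $w$ satisfies $d(w,x)\ge2^{j-1}$. If $w$ were in $K_{l'}(x)$, then so would be $\mathrm{Ball}(w,2^{j-4})$. By (10), that ball has volume greater than $16^{j-m/50}$. So $w\notin K_{l'}(x)$.

By (A2), the function $\operatorname{diam}P+|\cdot-o|$, in Euclidean terms, therefore varies by a bounded factor on $\mathrm{Ball}(y,2^l)$. A geodesic from $o$ of length $2^{j+1}$ is covered by a chain of $O(2^m)$ such balls. So its diameter is at most $e^{C2^m}\operatorname{diam}P$. ∎

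Fix a disk $B\ni0$. Let $G_n(x,y)$ be the voltage at $y$ for a unit current from $x$ to the vertices outside $B$. For the rest of this section $C$ may be random, but it is tight in $n$.

Resistance is at most graph distance, so $G_n\le C2^n$. Put $t=G_n(x,y)$. The function $\min(G_n(x,\cdot),t)$ has energy at most $t$ and equals $t$ on some path $P$ from $x$ to $y$. By (5) and the capacity bound for planar continua,
$$G_n(x,y)\le C\log(C/\operatorname{diam}P)\le C\log(C/|x-y|).\tag{11}$$
Define
$$\Sigma_n(x,\delta)=\sum_{y:\,d_n(x,y)\le\delta}G_n(x,y)\,\mu_n(y).$$

**Lemma 15.** If $\delta_n\to0$, then $\Sigma_n(x,\delta_n)\to0$ in probability, both for $x=o$ and for a uniform corner $x$ of $B$.

*Proof.* By Theorem 1, $\rho_n$ is bounded below in probability. Apply Lemma 14 and (9) with a union bound over scales. With a tight $C$, for all $n/2\le j\le n$,
$$\log(C/\rho_j)\le C2^{n-j},\qquad|\mathrm{Ball}(o,2^{j+1})|\le C2^{n-j}16^j .$$
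By (11), distances in $[2^j,2^{j+1}]$ contribute at most $C4^{j-n}$. Distances $O(2^{n/2})$ contribute $o(1)$, by (9) and $G_n\le C2^n$. Summing proves the case $x=o$.

The estimates of Lemma 14 and (9) do not depend on the coordinate, so (2) transfers them to a uniform corner. ∎

*Proof of Theorem 2.* It suffices to work almost surely along subsequences. By (11) and (I2), if $\delta_n\to0$ slowly enough, then for each $\delta$,
$$\sup_x\sum_{y:\ d_n(x,y)>\delta_n,\ |x-y|\le\delta}G_n(x,y)\mu_n(y)\le C\delta^c+o(1).\tag{12}$$

Call $x$ a *trap* if $\Sigma_n(x,\delta_n)>\varepsilon_n$. By Lemma 15 we can choose $\varepsilon_n\to0$ so that the traps have $\mu_n$-mass tending to $0$. Let $\mu_n'$ be $\mu_n$ multiplied by $4^{-n}$ on traps. Then $\mu_n'\to\mu$, and
$$\lim_{\delta\to0}\limsup_n\sup_x\sum_{|y-x|\le\delta}G_n(x,y)\mu_n'(y)=0.\tag{13}$$
Indeed, traps contribute $O(2^{-n})$. By the maximum principle, the potential of the other vertices in $\overline B(x,\delta)$ is largest at one of them. There it is bounded by $\varepsilon_n$ plus the right side of (12) for $2\delta$.

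For $g\in C(\overline B)$, put $u_n=\sum_yG_n(\cdot,y)g(y)\mu_n'(y)$. At distance more than $\delta$ from $y$, the function $G_n(\cdot,y)$ agrees with a truncation of bounded energy, by (11). By (A3) and the maximum principle, it is asymptotically equicontinuous there, up to $\partial B$ and uniformly in $y$. With (13), this makes $u_n$ asymptotically equicontinuous.

The function $u_n$ minimizes $\mathcal E(u)-2\int ug\,d\mu_n'$ among functions vanishing outside $B$. By Lemma 12, (7) and Proposition 13, every limit minimizes $\sigma\int|\nabla u|^2-2\int ug\,d\mu$. Thus, uniformly,
$$u_n\to Ug:=\sigma^{-1}\int_BG(\cdot,y)g(y)\,\mu(dy),\tag{14}$$
where $G$ is the Green function of $-\Delta$ in $B$.

The operator $U$ is the potential operator of Liouville Brownian motion killed on leaving $B$. By (I2) it maps bounded functions into $C_0(B)$. So the killed process is Feller, and its generator has graph $\{(Ug,-g):g\in C_0(B)\}$.

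Consider the continuous-time walk with generator
$$L_nu(x)=\mu_n'(x)^{-1}\sum_{y\sim x}(u(y)-u(x)).$$
We have $L_nu_n=-g$ in $B$, so (14) is convergence of generators. By [EK, Theorems 1.6.1 and 4.2.11], this walk, killed outside $B$, converges to the killed diffusion from any convergent sequence of starting points.

With $\mu_n$ in place of $\mu_n'$, we get simple random walk jumping at rate $16^n$. The two walks differ only in their holding times at traps. Started from $o$, the expected time at traps before leaving $B$ is at most
$$\Sigma_n(o,\delta_n)+C\delta^c+C\log(C/\delta)\,\mu_n(\text{traps})+o(1).$$
This is negligible, so the two walks have the same limit.

The law of large numbers passes to discrete time. Liouville Brownian motion on $\mathbb C$ does not explode, since planar Brownian motion is recurrent. Letting $B\uparrow\mathbb C$ finishes the proof. ∎

## 10. Proof of Theorem 3

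Choose $n$ with $16^n\le N<16^{n+1}$. Pass to a subsequence along which $(M_N,d_n,\mu_n)$, with its three marks, converges to an LQG sphere.

*Comparison with the infinite map.* Pick an independent uniform corner $x$ and an independent uniform vertex $x^*$. Peel from $x$, always at a vertex nearest to $x$, and fill the regions that do not contain $x^*$. Stop when the boundary reaches distance $s2^n$.

If the limiting distance from $x$ to $x^*$ exceeds $s$, at least $\delta N$ vertices remain unexplored, with probability tending to one as $\delta\to0$. By (1), a given explored map with perimeter $q$ and $v\le(1-\delta)N$ vertices has probability at most
$$C\delta^{-3/2}C(q)\rho^{-v}.$$
This is a constant times its probability in $M$.

Attach an independent uniform infinite map of the $q$-gon. On the event considered, we obtain an infinite map whose law is at most $C_\delta$ times that of $M$. Every convergence in probability proved above therefore holds for it.

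As in Lemma 2(a), the shared ball of radius $s$ in the sphere is conformally or anticonformally identified with the corresponding ball in the cone. Repeat this for an independent sequence of pairs $(x,x^*)$ and all rational $s$. The resulting balls cover the sphere. So every point has a neighbourhood in which:

1. $M_N$ has conformal coordinates converging to a conformal or anticonformal chart of the sphere;
2. Lemma 12(a,b) holds with $A=\sigma\,\mathrm{Id}$;
3. Lemma 15 holds for a uniform corner.

*The embedding.* Shrink the neighbourhoods so that each avoids two of the three marks. In the coordinates of item 1, the uniformizing maps are univalent meromorphic functions omitting two fixed values. They form a normal family.

Any limit is a map of the sphere that is locally holomorphic or antiholomorphic. It separates the three marks, so it is nonconstant. By Hurwitz's theorem it is locally injective. Hence it is a Möbius map or the conjugate of one, and it sends the marks to $0,1,\infty$. Mirror symmetry removes the orientation ambiguity, as in §6.

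*The walk.* Cover the sphere by finitely many small disks on which items 2 and 3 hold. Speed up the walk on the union of their traps. By §9, the modified walk converges from every starting point until it leaves such a disk. The strong Markov property gives convergence for all times.

Given the unrooted map, the root is stationary for the original walk. So the expected time that walk spends at traps up to time $t$ is $t$ times their volume fraction, which tends to $0$. ∎
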